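\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}{Remark}
\newtheorem{defn}{Definition}
\newtheorem{expl}{Example}

\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Tot}{\operatorname{Tot}}
\newcommand{\perf}{\mathrm{perf}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\SW}{\mathbb W}
\newcommand{\U}{\mathcal U}
\newcommand{\bu}{\bullet}

\begin{document}

\title{Almost all of the divided beta family exists in every chromatic localization of the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}
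\maketitle

\begin{abstract}
Let $p$ be an odd prime. We prove that for every height $h\geq2$, a part of density one of the divided beta family detects homotopy classes of the $E(h)$-local sphere. Likewise, each Adams-Novikov differential $d_r$ for the sphere vanishes on a part of density one of the 2-line. The result reaches asymptotically the whole range of denominators allowed by Miller, Ravenel and Wilson, including $\beta_{sp^n/j}$ with $j>p^n$ and the elements of higher order. The proof maps the spherical Witt vectors of the perfected cobar complex to an ultrapower of the Adams-Novikov resolution. We do not prove survival in the sphere itself.
\end{abstract}

\section{Introduction}\label{Intro}

Fix an odd prime $p$ and let $S$ be the $p$-local sphere. By chromatic convergence \cite{RavNP}, $S$ is the homotopy limit of its localizations $L_hS$ at the Johnson-Wilson theories $E(h)$. The basic classes of height 1 form the 1-line of the Adams-Novikov spectral sequence, and all of them are permanent cycles. The basic classes of height 2 form the 2-line. Miller, Ravenel and Wilson \cite{MRW} showed that it is generated by the \emph{divided beta family}
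\[
\beta_{sp^n/j,k}\in\Ext^{2,t}_{BP_*BP}(BP_*,BP_*),\qquad t=2(p^2-1)sp^n-2(p-1)j.
\]
Put $a_0=1$ and $a_n=p^n+p^{n-1}-1$ for $n\geq1$. The element $\beta_{sp^n/j,k}$ has order $p^k$. It is defined for the \emph{admissible} tuples $(s,n,j,k)$: those with $s,j\geq1$, $p\nmid s$, $1\leq k\leq n+1$,
\[
p^{k-1}\mid j,\qquad j\leq a_{n-k+1},\qquad\text{and } j\leq p^n\text{ if }s=1.
\]
We omit $k$ from the notation when $k=1$.

Behrens' spectra $Q(\ell)$ \cite{BehMod} describe this family through isogenies of elliptic curves. Behrens \cite{BehCong} proved that they detect it when $p\geq5$ and $\ell$ generates $\Z_p^\times$ topologically. Larson \cite{Larson} computed the $E_2$-term for $Q(2)$ at $p=3$ and conjectured that it detects the algebraic family there. Such statements concern homotopy groups only for the beta elements that survive, and deciding which ones do has been a basic problem since \cite{MRW}.

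The established positive results cover a small part of the family. For $p\geq5$, Oka proved that $\beta_{sp^n/j}$ survives when $s,n\geq2$ and $j\leq2^{n-1}p$, and the range $n=2$, $j<p^2$ was completed by Shimomura and by Hong and Wang; see \cite{HW} for these results and their sources. For $p=3$ there are the 144-periodic families of \cite{BP,BS}. All of these together have density zero. (Much larger families are claimed in \cite{JLin}. The later paper \cite{HW} treats even the case $n=2$ as open, and we do not use those claims.) Some beta elements do not survive, notably the odd-primary Kervaire classes for $p\geq5$ \cite{RavArf}; the Kervaire problem at $p=3$ is addressed in \cite{OAI}. The homotopy of $L_2S$ was computed in \cite{SY,ShW}, and when $p$ is large relative to $h$ the spectral sequence for $L_hS$ collapses by sparseness. Neither fact helps when $p$ is fixed and $h$ grows.

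Our main theorem treats all heights. We say that a class \emph{survives to $E_r$} if $d_\rho$ vanishes on it for every $\rho<r$.

\begin{thm}\label{main}
Let $p$ be odd, $k\geq1$ and $\epsilon>0$.
\begin{enumerate}[(a)]
\item For every $r\geq2$ there are integers $s_0,n_0$ such that $\beta_{sp^n/j,k}$ survives to $E_r$ in the Adams-Novikov spectral sequence for $S$ whenever $(s,n,j,k)$ is admissible and
\begin{equation}\label{range}
s\geq s_0,\qquad n\geq n_0,\qquad j\leq\Bigl(1+\frac1p-\epsilon\Bigr)p^{n-k+1}.
\end{equation}
\item For every $h\geq2$ there are integers $s_0,n_0$ such that, for admissible tuples satisfying \eqref{range}, $\beta_{sp^n/j,k}$ detects an element of order $p^k$ in $\pi_*L_hS$.
\end{enumerate}
\end{thm}

The constant $1+1/p$ is optimal, since the elements do not exist beyond it. The essential point is that $s_0$ does not depend on $n$. This uniformity gives the following density theorem, in which the length of a finite $p$-group is the base $p$ logarithm of its order.

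\begin{thm}\label{density}
Let $p$ be odd. For every $r\geq2$, the Adams-Novikov spectral sequence for $S$ satisfies
\[
\lim_{N\to\infty}\ \frac{\sum_{t\leq N}\operatorname{length}E_r^{2,t}}{\sum_{t\leq N}\operatorname{length}E_2^{2,t}}=1.
\]
For every $h\geq2$, the same holds with $E_r^{2,t}$ replaced by the subgroup of $E_2^{2,t}$ of classes that become permanent cycles in the $E(h)$-based Adams spectral sequence for $L_hS$. That subgroup injects into the $E_\infty$-term.
\end{thm}

\begin{rmk}
The natural goal is the same theorem for $S$ in place of $L_hS$, and we do not reach it. Our $s_0$ and $n_0$ depend on $r$, and they are not effective. What follows for $S$ is that a positive proportion of the 2-line can die only through differentials of unbounded length, which no single chromatic localization detects.
\end{rmk}

The idea is that most beta elements are, up to a small power of $v_1$, high Frobenius powers of simpler classes. After Frobenius is inverted, the mod $p$ cobar complex lifts canonically to the sphere by spherical Witt vectors \cite{Ell2,BSY,NY}. We show that survival in this lift implies survival of high Frobenius powers to any given page. In the lift all exponents $n$ are identified, so one bound on $v_2$-torsion serves for all of them.

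The use of ultraproducts is suggested by \cite{BSS}, the $p$-th power argument of Proposition \ref{period} is of the kind used in \cite{HS}, and discarding arbitrarily small powers of $v_1$ is borrowed from Faltings' almost mathematics. The closest result we know is W.\ Lin's theorem \cite{WLin} that the 2-primary Kervaire classes $h_i^2$ survive to any given Adams page for large $i$. It is proved by showing that the target groups vanish.

Section \ref{outline} lists the results that make up the proof. Sections \ref{witt} and \ref{obstructions} prove them. In Section \ref{proofs} we deduce Theorems \ref{main} and \ref{density}, and Section \ref{examples} gives examples.

\section{Statement of main results}\label{outline}

A cosimplicial spectrum $X^\bu$ has a Bousfield-Kan spectral sequence with $E_2^{f,b}=H^f(\pi_bX^\bu)$ and $d_r:E_r^{f,b}\to E_r^{f+r,b+r-1}$. Let $MU$ be $p$-localized, and put
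\[
A^\bu=\pi_*\bigl(MU^{\wedge(\bu+1)}\bigr),
\]
regarded as an ungraded cosimplicial ring. We view $BP_*$ as a subring of $A^0$. Then $H^*(A^\bu/I)=\Ext^*_{BP_*BP}(BP_*,BP_*/I)$ for invariant ideals $I$.

For a perfect $\F_p$-algebra $R$, let $\SW(R)$ be its ring of spherical Witt vectors \cite[Example 5.2.7]{Ell2}. This is a connective $p$-complete $\E_\infty$-ring, functorial in $R$, with $\pi_0\SW(R)=W(R)$ and $H\F_p\wedge\SW(R)\simeq HR$. As a spectrum it is the $p$-completion of a wedge of copies of $S$. We write $[y]$ for the Teichm\"uller representative of $y\in R$, and $W_l(R)=W(R)/p^l$.

\begin{defn}
A \emph{perfect diagram} is a cosimplicial perfect $\F_p$-algebra $R^\bu$ with an element $v_1\in R^0$ such that $d^0v_1=d^1v_1$ and $v_1$ is a nonzerodivisor in each $R^f$. An element $y\in R^0$ is \emph{$J$-invariant} if $d^0y\equiv d^1y\pmod{v_1^J}$.
\end{defn}

Fix a nonprincipal ultrafilter $\U$ on $\mathbb N$. Write $(-)^\U$ for the ultrapower and $(-)_\perf$ for the colimit along Frobenius. Our main perfect diagrams are
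\[
P^\bu=(A^\bu/p)_\perf\quad\subset\quad P_\U^\bu=\bigl((A^\bu/p)^\U\bigr)_\perf .
\]

Fix integers $k,J\geq1$. For $0\leq\eta\in\Z[1/p]$ put $v^\eta=[v_1^{\eta/p^{k-1}}]$. A perfect diagram is a cosimplicial algebra over $\F_p[v_1^{1/p^\infty}]$, so we may define cosimplicial spectra
\[
X(R)=\SW(R^\bu)\wedge S/p^k,\qquad Q(R)=\operatorname{cofiber}\bigl(v^J:X(R)\to X(R)\bigr).
\]
Since $v$ is a nonzerodivisor on each $W_l(R^f)$, we have
\begin{equation}\label{homotopy}
\pi_bX(R)=W(R^\bu)\otimes\pi_b(S/p^k),\qquad \pi_bQ(R)=\pi_bX(R)/v^J .
\end{equation}
Thus $\pi_bQ(R)$ is a finite sum of cosimplicial modules $W_l(R^\bu)/v^J$ with $l\leq k$, and it vanishes for $0<b<2p-3$. Also
\begin{equation}\label{teich}
y\equiv y'\pmod{v_1^J}\quad\Longrightarrow\quad[y]\equiv[y']\pmod{(p^k,v^J)},
\end{equation}
because modulo $p^k$ the element $[y]$ is the $p^{k-1}$-st power of any lift of $y^{1/p^{k-1}}$. Hence a $J$-invariant $y$ gives a class $[y]\in E_2^{0,0}(Q(R))$.

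The first result connects these objects to the sphere.

\begin{prop}\label{transfer}
Let $(K_i)$ be a sequence of integers tending to infinity. There is a map from the spectral sequence of $X(P_\U)$ to the ultrapower of the Adams-Novikov spectral sequence for $S/p^k$, the latter summed over all even shifts of internal degree. On $E_2^{*,0}$ it is induced by a map of cosimplicial rings
\[
\Theta:W_k(P_\U^\bu)\to(A^\bu/p^k)^\U,\qquad \Theta\bigl([(\bar y_i)_i^{1/p^e}]\bigr)=\bigl(y_i^{\,p^{K_i-e}}\bigr)_i ,
\]
where $y_i\in A^\bu$ is any lift of $\bar y_i\in A^\bu/p$.
\end{prop}

The next two results control the differentials for $Q(R)$.

\begin{prop}\label{period}
Let $R^\bu$ be a perfect diagram, let $z\in R^0$ be $J$-invariant, and put $e=kr+1$. Then multiplication by $[z]^{p^e}$ on $E_2(Q(R))$ commutes with $d_\rho$ for all $\rho<r$.
\end{prop}

Call an element \emph{almost zero} if it is killed by $v^\eta$ for every $\eta>0$, and call a module almost zero if all its elements are. Almost zero modules are closed under subquotients and extensions.

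\begin{prop}\label{vanishing}
Let $y\in BP_*$ be $J$-invariant in $P^0$ and congruent modulo $v_1$ to a positive power of $v_2$. Put $c=[y]$.
\begin{enumerate}[(a)]
\item For $f\geq5$ and all $b$, the module $E_2^{f,b}(Q(P))[c^{-1}]$ is almost zero.
\item If $p=3$, the image of $d_4(c)$ in $E_2^{4,3}(Q(P))[c^{-1}]$ is almost zero.
\end{enumerate}
\end{prop}

Part (b) makes sense because rows 1 and 2 vanish, so that $E_4^{4,3}\subset E_2^{4,3}$.

We apply this to the elements $x_i\in v_2^{-1}BP_*$ of \cite[\S5]{MRW}. We use the following facts about them.
\begin{itemize}
\item The element $x_i$ is congruent to $v_2^{p^i}$ modulo $v_1$ and is invariant modulo $(p,v_1^{a_i})$.
\item For $i\geq2$,
\begin{equation}\label{recursion}
x_i\equiv x_{i-1}^p\pmod{v_1^{b_i}},\qquad b_i=(p+1)(p^{i-1}-1).
\end{equation}
\item The element $\beta_{sp^n/j,k}$ is the image of $x_n^s/p^kv_1^j\in H^0(BP_*/(p^\infty,v_1^\infty))$ under the two connecting homomorphisms.
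\end{itemize}

Fix $m\geq2$ and take $J=a_m-1$. Write $x_m=v_2^{p^m}+v_1g$ and expand $x_m^s$ binomially. This shows that there is an $s_1\geq1$ such that for all $s\geq s_1$ we can choose a homogeneous $y_s\in BP_*$ with
\[
y_s\equiv x_m^s\pmod{v_1^J}.
\]
Each $y_s$ is $J$-invariant, and $y_sy_{s'}\equiv y_{s+s'}\pmod{v_1^J}$.

\begin{thm}\label{lifting}
Given $k$, $m$ and $r$, there is an $s_0\geq s_1$ with the following property. For every sequence of integers $\sigma_i\geq s_0$, the class
\[
v\cdot[(y_{\sigma_i})_i]\in E_2^{0,0}(Q(P_\U))
\]
survives to $E_r$.
\end{thm}

\section{Spherical Witt vectors and the Adams-Novikov resolution}\label{witt}

\subsection{A universal property}

The periodic sphere used below is only an $\E_2$-ring, so we need the $\E_2$ form of the universal property of $\SW(R)$. Statements of this kind appear in \cite{NY}; we include a proof.

\begin{lem}\label{universal}
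Let $R$ be a perfect $\F_p$-algebra. Let $B$ be a connective $p$-complete $\E_2$-ring with $\pi_0B$ $p$-torsion-free. Then
\[
\Map_{\E_2}(\SW(R),B)\to\Hom_{\mathrm{Ring}}(R,\pi_0B/p)
\]
is an equivalence.
\end{lem}

\begin{proof}
Let $L$ be the $\E_2$-cotangent complex of $\SW(R)$. By \cite[Theorem 7.3.5.1]{HA}, $\Sigma^2L$ is the cofiber of $\operatorname{THH}(\SW(R))\to\SW(R)$. On mod $p$ homology this is the map $\operatorname{HH}(R/\F_p)\to R$, which is an equivalence because $R$ is perfect. Both spectra are connective, so $p$ acts invertibly on $L$.

The homotopy groups of $B$ are derived $p$-complete, so all spaces of maps from $L$ to their shifts are contractible. For $b\geq1$, the map $\tau_{\leq b}B\to\tau_{\leq b-1}B$ is a square-zero extension of $\E_2$-rings by a shift of $\pi_bB$ \cite[Corollary 7.4.1.28]{HA}. Hence
\[
\Map_{\E_2}(\SW(R),B)\simeq\Hom_{\mathrm{Ring}}(W(R),\pi_0B).
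\]
The ring $\pi_0B$ is $p$-torsion-free and derived $p$-complete, so it is $p$-adically complete. The classical universal property of $W(R)$ finishes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{transfer}}

Let $T=\bigvee_{w\in\Z}S^{2w}$ be the Thom spectrum of the double loop map $\Z\simeq\Omega^2BU(1)\to\Omega^2BU\simeq\Z\times BU$. It is an $\E_2$-ring with $\pi_*T=(\pi_*S)[u^{\pm1}]$, where $|u|=2$ \cite{Rot}. Put
\[
C^\bu=MU^{\wedge(\bu+1)}\wedge T.
\]
This is a cosimplicial $\E_2$-ring with $\pi_0C^\bu=A^\bu$. The spectral sequence of $C^\bu\wedge S/p^k$ is the sum of all even shifts of the Adams-Novikov spectral sequence for $S/p^k$.

For a spectrum $Y$ let $Y^\U=\operatorname{colim}_{I\in\U}\prod_{i\in I}Y$. This functor is exact and lax symmetric monoidal, and $\pi_*(Y^\U)=(\pi_*Y)^\U$. Each $\Tot_f$ is a finite limit. So the spectral sequence of $(C^\bu\wedge S/p^k)^\U$ is, page by page, the ultrapower of that of $C^\bu\wedge S/p^k$.

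Let $B^\bu$ be the $p$-completion of $\tau_{\geq0}\bigl((C^\bu)^\U\bigr)$. It is a cosimplicial connective $\E_2$-ring. Its $\pi_0$ is the $p$-adic completion of the torsion-free ring $(A^\bu)^\U$. Thus $\pi_0B^\bu$ is $p$-torsion-free, and $\pi_0B^\bu/p=(A^\bu/p)^\U$.

Define
\[
\theta:P_\U^\bu\to(A^\bu/p)^\U,\qquad(\bar y_i)_i^{1/p^e}\mapsto\bigl(\bar y_i^{\,p^{K_i-e}}\bigr)_i.
\]
This makes sense because $K_i\geq e$ for all but finitely many $i$. It is a map of cosimplicial rings, because Frobenius is a natural ring endomorphism.

By Lemma \ref{universal}, the spaces $\Map_{\E_2}(\SW(P_\U^f),B^{f'})$ are discrete and naturally identified with sets of ring maps. So $\theta$ lifts uniquely to a map of cosimplicial $\E_2$-rings $\SW(P_\U^\bu)\to B^\bu$. Smashing with $S/p^k$ gives
\[
X(P_\U)\to B^\bu\wedge S/p^k\simeq\tau_{\geq0}\bigl((C^\bu)^\U\bigr)\wedge S/p^k\to(C^\bu\wedge S/p^k)^\U,
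\]
and hence the map of spectral sequences. On $\pi_0$ it is a ring map $\Theta$ lifting $\theta$.

Finally, $\Theta([z])$ is the $p^{k-1}$-st power of $\Theta([z^{1/p^{k-1}}])$, which is a lift of $\theta(z^{1/p^{k-1}})$. Modulo $p^k$, this power does not depend on the lift. This gives the stated formula.\qed

\section{Computation of the obstructions}\label{obstructions}

\subsection{Proof of Proposition \ref{period}}

Let $\Lambda=\SW(\F_p[v_1^{1/p^\infty}])$, and let $N$ be the finite $\Lambda$-module $(\Lambda/v^J)\wedge S/p^k$. Then $Q(R)=\SW(R^\bu)\wedge_\Lambda N$. This is a module over the cosimplicial associative $\SW(R^\bu)$-algebra
\[
\mathcal E^\bu=\SW(R^\bu)\wedge_\Lambda\End_\Lambda(N).
\]
The spectral sequence of $\mathcal E^\bu$ is multiplicative and acts on that of $Q(R)$.

The identity of $N$ is killed by $p^k$, since $p$ is odd. It is also killed by $v^{2J}$, since the square of an element acts trivially on its cofiber. So both elements annihilate $\pi_*\mathcal E^\bu$.

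The element $z^p$ is $pJ$-invariant. By \eqref{teich}, $d^0[z]^p-d^1[z]^p$ lies in $(p^k,v^{pJ})$, and therefore vanishes in $\pi_0\mathcal E^1$. So $[z]^p$ defines a class $w\in E_2^{0,0}(\mathcal E)$. This class is central, because it comes from the commutative base ring.

If a power $w'$ of $w$ survives to $E_\rho$, the Leibniz rule gives
\[
d_\rho(w'^{\,p^k})=p^kw'^{\,p^k-1}d_\rho(w')=0.
\]
By induction $w^{p^{kr}}$ survives to $E_r$. It acts on $E_2(Q(R))$ as multiplication by $[z]^{p^e}$.\qed

\subsection{Cohomology of the stabilizer group}

Let $E$ be the Lubin-Tate theory of height 2 over $\F_{p^2}$, so that $E_*/p=\F_{p^2}[[u_1]][u^{\pm1}]$. Let $G$ be the extended Morava stabilizer group. For $p\geq5$, $G$ has $p$-cohomological dimension 4.

For $p=3$ we use two facts from \cite{GHMR}. First, $G=G^1\times Z$, where $Z=1+3\Z_3$ is central. The subgroup $Z$ acts trivially on $E_*/3$. Second, there is an exact sequence of $\Z_3[[G^1]]$-modules
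\begin{equation}\label{duality}
0\to\Z_3[[G^1/G_{24}]]\to C_2\to C_1\to\Z_3[[G^1/G_{24}]]\to\Z_3\to0.
\end{equation}
Here $C_1$ and $C_2$ are projective, and $G_{24}$ is a subgroup of order 24.

\begin{lem}\label{bounded}
Let $p=3$. There is an integer $\kappa$ such that, for all $j\geq1$, the element $v_1^\kappa$ annihilates $H^f(G^1,E_*/(3,v_1^j))$ for $f\geq4$ and $H^f(G,E_*/(3,v_1^j))$ for $f\geq5$.
\end{lem}

\begin{proof}
Let $C\subset G_{24}$ be a subgroup of order 3. It acts faithfully on $E_0/3$. Otherwise it would act faithfully by automorphisms on the universal deformation over $E_0/3$. The generic fiber of that deformation has height 1, so its automorphism group embeds in $\Z_3^\times$, which has no element of order 3.

Hence some element $g$ of the fraction field of $E_0/3$ has trace 1 under $C$. For large $\lambda$, the element $v_1^\lambda g$ lies in $E_*/3$ and has trace $v_1^\lambda$. So $v_1^\lambda$ kills $H^{>0}(C,M)$, and therefore $H^{>0}(G_{24},M)$, for $M=E_*/(3,v_1^j)$ and every $j$.

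By \eqref{duality}, for $f\geq4$ the group $H^f(G^1,M)$ is an extension of subquotients of $H^f(G_{24},M)$ and $H^{f-3}(G_{24},M)$. It is thus killed by $v_1^{2\lambda}$. Since $Z\cong\Z_3$ acts trivially on $M$, we have $H^f(G,M)\cong H^f(G^1,M)\oplus H^{f-1}(G^1,M)$. So we may take $\kappa=2\lambda$.
\end{proof}

\subsection{Proof of Proposition \ref{vanishing}}

Consider the perfect diagram of continuous cochains
\[
D^\bu=\Map_c(G^\bu,E_*/p)_\perf .
\]
For $p=3$, define $\bar D^\bu$ in the same way from $G/Z\cong G^1$. Inflation is a map of perfect diagrams $\bar D^\bu\to D^\bu$, and $\bar D^0=D^0$. A complex orientation of $E$ gives a map $P^\bu\to D^\bu$.

Put $x=J/p^{k-1}$. Then $P^\bu/v_1^x$ is the colimit along Frobenius of the rings $A^\bu/(p,v_1^{xp^e})$, and similarly for $D^\bu$ and $\bar D^\bu$. In these quotients, inverting $y$ is the same as inverting $v_2$. Morava's change of rings theorem \cite{Dev}, applied at each stage of the colimit, gives
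\[
H^f(P^\bu/v_1^x)[y^{-1}]\cong H^f(D^\bu/v_1^x)=\operatorname{colim}_eH^f\bigl(G,E_*/(p,v_1^{xp^e})\bigr).
\]
For any perfect diagram, the $p$-adic filtration of $W_l(R^\bu)/v^J$ is finite, with all quotients equal to $R^\bu/v_1^x$. By \eqref{homotopy} and the five lemma, we obtain
\begin{equation}\label{compare}
E_2^{f,b}(Q(P))[c^{-1}]\cong E_2^{f,b}(Q(D)).
\end{equation}

If $p\geq5$, the colimit above vanishes for $f\geq5$. If $p=3$ and $f\geq5$, Lemma \ref{bounded} shows that its $e$-th term is killed by $v_1^\kappa$. In the perfection, this element is $v_1^{\kappa/3^e}$. Every class of the colimit comes from arbitrarily late terms, so the colimit is almost zero. By the same filtration, $E_2^{f,b}(Q(D))$ is almost zero for $f\geq5$. This proves (a).

Now let $p=3$. The same argument for $G^1$ shows that $E_2^{4,3}(Q(\bar D))$ is almost zero. The image of $y$ in $\bar D^0=D^0$ is $J$-invariant for $\bar D^\bu$, since it is fixed by $G$ modulo $v_1^J$. So the image of $c$ in $E_2^{0,0}(Q(D))$ comes from $E_2^{0,0}(Q(\bar D))$. By naturality, the image of $d_4(c)$ in $E_2^{4,3}(Q(D))$ comes from $E_2^{4,3}(Q(\bar D))$, and so it is almost zero. Now \eqref{compare} gives (b).\qed

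\subsection{Proof of Theorem \ref{lifting}}

We first work in $Q(P)$. Put $c_s=[y_s]$ for $s\geq s_1$. By \eqref{teich}, $c_sc_{s'}=c_{s+s'}$, so all the $c_s$ define the same localization. Let $e=kr+1$ and $\Pi=s_1p^e$.

By Proposition \ref{period}, multiplication by $c_\Pi=c_{s_1}^{p^e}$ commutes with $d_\rho$ for $\rho<r$. Multiplication by $v^\eta$ commutes with all differentials, since it is a self-map of $Q(P)$.

Fix $\sigma$ with $s_1\leq\sigma<s_1+\Pi$. We claim that for each $2\leq\rho\leq r$ there is an $N$ such that
\[
\xi=v^{\rho/p^r}c_\Pi^Nc_\sigma
\]
survives to $E_\rho$. This is clear for $\rho=2$. Suppose that it holds for some $\rho<r$, and consider $d_\rho(\xi)\in E_\rho^{\rho,\rho-1}$. There are three cases.
\begin{itemize}
\item If $\rho<2p-2$, this group is zero by \eqref{homotopy}.
\item If $\rho\geq5$, it is a subquotient of $E_2^{\rho,\rho-1}$, compatibly with $c_\Pi$ and the powers of $v$. By Proposition \ref{vanishing}(a), $d_\rho(\xi)$ is killed by $v^{1/p^r}c_\Pi^{N'}$ for some $N'$.
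\item The only other case is $p=3$ and $\rho=4$. Here $d_4(\xi)$ is a multiple of $d_4(c_\sigma)$, and Proposition \ref{vanishing}(b) gives the same conclusion.
\end{itemize}
In each case $v^{1/p^r}c_\Pi^{N'}\xi$ survives to $E_{\rho+1}$ for some $N'$. This proves the claim.

We have $r/p^r\leq1$, and there are only finitely many $\sigma$. So there is an $s_0\geq s_1$ such that $vc_s$ survives to $E_r$ for every integer $s\geq s_0$. The same then holds for its image in $Q(P_\U)$.

Now let $(\sigma_i)$ be a sequence with $\sigma_i\geq s_0$. On a set belonging to $\U$ we can write $\sigma_i=\sigma+p^eN_i$, with $N_i\geq0$ and with one fixed $\sigma$ satisfying $s_0\leq\sigma<s_0+p^e$.

If $N_i<s_1$ on a set in $\U$, then $(\sigma_i)$ is constant on a set in $\U$, and we are done. Otherwise $z=(y_{N_i})_i$ is a $J$-invariant element of $P_\U^0$, and \eqref{teich} gives
\[
v\cdot[(y_{\sigma_i})_i]=[z]^{p^e}\cdot vc_\sigma .
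\]
This class survives to $E_r$ by Proposition \ref{period}, applied to $P_\U^\bu$.\qed

\section{Survival of the beta family}\label{proofs}

\subsection{Proof of Theorem \ref{main}(a)}

Choose $m\geq2$ with $3/p^m\leq\epsilon$, and put $J=a_m-1$. Let $s_0$ be given by Theorem \ref{lifting} with $r+1$ in place of $r$.

Let $s\geq s_0$ and $K\geq2k-2$. Then $y_s^{p^K}$ is invariant modulo $(p^k,v_1^{Jp^{K-k+1}})$. If $p^{k-1}\mid j$ and $j\leq Jp^{K-k+1}$, then $v_1^j$ is invariant modulo $p^k$, and we may define
\[
\gamma(s,K,j)=\left[\frac{(d^0-d^1)\,y_s^{p^K}}{v_1^{\,j}}\right]\in H^1(A^\bu/p^k).
\]
Put $j_K=(J-1)p^{K-k+1}$.

\begin{lem}\label{moore}
There is a $K_0$ such that for all $K\geq K_0$ and $s\geq s_0$, and all $j\leq j_K$ divisible by $p^{k-1}$, the class $\gamma(s,K,j)$ survives to $E_r$ in the Adams-Novikov spectral sequence for $S/p^k$.
\end{lem}

\begin{proof}
The Adams self-map of $S/p^k$ induces multiplication by $v_1^{p^{k-1}}$, up to a unit \cite{Adams}. So it suffices to treat $j=j_K$.

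Suppose the lemma fails. Then there are $K_i\to\infty$ and $\sigma_i\geq s_0$ such that no $\gamma(\sigma_i,K_i,j_{K_i})$ survives to $E_r$. Put $y=(y_{\sigma_i})_i\in P_\U^0$. By Theorem \ref{lifting}, $v[y]$ extends to an element of $\pi_0\Tot_rQ(P_\U)$.

Take its boundary in $\pi_{-1}\Tot_rX(P_\U)$. This vanishes on $\Tot_0$. Up to sign, it is represented in filtration 1 by the image of $v[y]$ under the connecting homomorphism of
\[
0\to W_k(P_\U^\bu)\xrightarrow{v^J}W_k(P_\U^\bu)\to W_k(P_\U^\bu)/v^J\to0.
\]
That image is the class of the cocycle $\zeta\in W_k(P_\U^1)$ determined by $v^{J-1}\zeta=(d^0-d^1)[y]$. Hence $\zeta$ survives to $E_r$ in the spectral sequence of $X(P_\U)$.

Now apply Proposition \ref{transfer} to the sequence $(K_i)$. We have
\[
\Theta([y])=\bigl(y_{\sigma_i}^{p^{K_i}}\bigr)_i,\qquad\Theta(v^{J-1})=\bigl(v_1^{\,j_{K_i}}\bigr)_i.
\]
The second element is a nonzerodivisor. So $\Theta(\zeta)$ represents the sequence $(\gamma(\sigma_i,K_i,j_{K_i}))_i$. This sequence therefore survives to $E_r$ in the ultrapower, which means that its entries survive to $E_r$ on a set in $\U$. This is a contradiction.
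\end{proof}

It remains to identify these classes. Put $n=m+K$. We claim that
\begin{equation}\label{identify}
y_s^{p^K}\equiv x_n^s\pmod{(p^k,v_1^{Jp^{K-k+1}})}\qquad\text{in }v_2^{-1}BP_*.
\end{equation}
We use an elementary fact: if $g\equiv g'\pmod d$, then for all $l\geq0$,
\[
g^{p^l}\equiv g'^{\,p^l}\pmod{(p^k,d^{\lceil p^{l-k+1}\rceil})}.
\]
It shows at once that $y_s^{p^K}\equiv x_m^{sp^K}$ modulo the ideal in \eqref{identify}. Next, for $m<i\leq n$ we have
\[
b_i=p^i+p^{i-1}-p-1\ \geq\ p^i+p^{i-1}-2p^{i-m}=Jp^{i-m}.
\]
So \eqref{recursion} and the same fact give $x_i^{p^{n-i}}\equiv x_{i-1}^{p^{n-i+1}}$ modulo that ideal. Combining these congruences proves \eqref{identify}.

Finally,
\[
j_K=(a_m-2)p^{n-m-k+1}=\Bigl(1+\frac1p-\frac3{p^m}\Bigr)p^{n-k+1}.
\]
Take $n_0=m+K_0$. An admissible tuple satisfying \eqref{range} then has $K\geq K_0$ and $j\leq j_K$. By \eqref{identify}, $\pm\beta_{sp^n/j,k}$ is the image of $\gamma(s,K,j)$ under the connecting homomorphism of
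\[
0\to BP_*\xrightarrow{p^k}BP_*\to BP_*/p^k\to0.
\]
By the geometric boundary theorem \cite[Theorem 2.3.4]{Green}, this homomorphism commutes with differentials up to sign. So Lemma \ref{moore} completes the proof.\qed

\subsection{Proof of Theorem \ref{main}(b)}\label{local}

The $E(h)$-based Adams spectral sequence of any spectrum $Y$ converges to $\pi_*L_hY$. It has a horizontal vanishing line at a finite page, with the page and the line independent of $Y$. This is a consequence of the Hopkins-Ravenel theorem; see \cite{RavNP,HSa}. So there is an $r(h)$ such that every class surviving to $E_{r(h)}$ is a permanent cycle.

The ring map $BP\to E(h)$ induces a map of spectral sequences. Apply the proof of part (a) with $r=r(h)$. The image of $\gamma(s,K,j)$ is then a permanent cycle for $L_h(S/p^k)$. The boundary of a representing homotopy class is an element of $\pi_*L_hS$ that is killed by $p^k$. It is represented on the 2-line by the image of $\pm\beta_{sp^n/j,k}$.

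We must check that this image has order $p^k$ in $E_\infty$. The $E_2$-term for $L_hS$ is computed by the chromatic resolution truncated at height $h$ \cite{HSa}. This gives exact sequences
\[
H^{f-h-1}\bigl(BP_*/(p^\infty,\dots,v_h^\infty)\bigr)\to\Ext^f_{BP_*BP}(BP_*,BP_*)\to\Ext^f_{E(h)_*E(h)}(E(h)_*,E(h)_*).
\]
For $f=2\leq h$ the first term vanishes, so the 2-line injects. By sparseness every nonzero differential has length at least $2p-1$, so none hits the 2-line. Thus the homotopy class has order exactly $p^k$.\qed

\subsection{Proof of Theorem \ref{density}}

No differential hits the 2-line, so $E_r^{2,t}\subset E_2^{2,t}$. By Subsection \ref{local}, the statement about $L_hS$ follows from the statement about $E_{r(h)}$.

By \cite[Theorem 2.6]{MRW}, the 2-line is a direct sum of cyclic groups, one for each triple $(s,n,j)$ that occurs in an admissible tuple. That summand is generated by $\beta_{sp^n/j,k}$ with the largest admissible $k$, and the elements with smaller $k$ generate its subgroups. Hence $\sum_{t\leq N}\operatorname{length}E_2^{2,t}$ is the number of admissible tuples of degree at most $N$. Also, $\sum_{t\leq N}\operatorname{length}E_r^{2,t}$ is at least the number of these tuples whose beta element survives to $E_r$.

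Put $M=N/(2p^2-2)$. For each $n$ with $p^n\leq M/10$, consider the tuples with
\[
k=1,\qquad j\leq p^n,\qquad 2\leq s\leq M/p^n,\qquad p\nmid s.
\]
They are admissible and have degree at most $N$, and there are at least $M/3$ of them. So for large $N$ the total number of tuples is at least a positive constant times $M\log M$.

Conversely, an admissible tuple has $j\leq(p+1)p^{n-1}$. If its degree is at most $N$, it follows that $sp^n\leq2M$. For given $n$ and $k$ there are therefore at most $2M/p^n$ values of $s$ and at most $2p^{n-2k+2}$ values of $j$. Moreover $n\leq\log_p(2M)$.

Fix $k_0$ and $\epsilon$, and choose $s_0,n_0$ in Theorem \ref{main}(a) to work for all $k\leq k_0$. We bound the tuples that the theorem does not cover.
\begin{itemize}
\item Those with $k>k_0$ number $O(p^{-2k_0}M\log M)$.
\item Those with $n<n_0$ number $O(M)$.
\item Those with $s<s_0$ number $O\bigl(\sum_{p^n\leq2M}p^n\bigr)=O(M)$.
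\item For $k\leq k_0$, at most $\epsilon p^{n-2k+2}+1$ admissible values of $j$ violate \eqref{range}. The corresponding tuples number $O(\epsilon M\log M)+O(M)$.
\end{itemize}
The constants in the $M\log M$ terms depend only on $p$. So the upper density of the tuples not covered is $O(\epsilon+p^{-2k_0})$. Letting $\epsilon\to0$ and $k_0\to\infty$ proves the theorem.\qed

\section{Examples}\label{examples}

We close by comparing Theorem \ref{main} with the known differentials on the 2-line.

\begin{expl}
For $p\geq5$, Ravenel \cite{RavArf} showed that $\beta_{p^n/p^n}$ supports a nonzero $d_{2p-1}$ for every $n\geq1$. So the hypothesis $s\geq s_0$ cannot be dropped. One might expect from this that $j=p^n$ is a barrier for every $s$, as is suggested in the introduction of \cite{HW}. Theorem \ref{main} shows that no differential of bounded length imposes such a barrier. For each $h$, the element $\beta_{sp^n/p^n+p^{n-2}}$ detects a class of $\pi_*L_hS$ once $s$ and $n$ exceed constants depending only on $p$ and $h$.
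\end{expl}

\begin{expl}
At $p=3$ the elements $\beta_{9t+4}$ fail to survive already in $L_2S$; see \cite[\S1]{BS}. So the hypothesis $n\geq n_0$ cannot be dropped either.

The same source records that the classes built from $v_2^{s3^n}/3v_1^{3^n}$ do not survive for $n\geq2$ and $3\nmid s$. This is consistent with Theorem \ref{main}, because the generators of \cite{MRW} use $x_n^s$ and not the plain power of $v_2$. For instance,
\[
\frac{x_2}{3v_1^9}=\frac{v_2^9}{3v_1^9}-\frac{v_2^7}{3v_1}.
\]
Neither term on the right gives a permanent cycle, but it is known that a linear combination of the two does \cite[\S1]{BS}.
\end{expl}

\begin{expl}
Take $p=3$ and $k=2$. For every $h\geq2$, the elements $\beta_{s3^n/j,2}$ with $3\mid j\leq3^{n-1}$ detect classes of order 9 in $\pi_*L_hS$ for all sufficiently large $s$ and $n$ with $3\nmid s$. By Theorem \ref{density}, a part of density one of the algebraic family in Larson's conjecture \cite{Larson} consists of homotopy classes of $L_hS$. These can be followed along $L_hS\to L_2S\to Q(2)$.
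\end{expl}

\end{document}
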